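\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fre}{\mathfrak e}
\newcommand{\T}{\mathcal T_{\fre}}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{Tr}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Critical bounds for infinitely many gaps]
{Critical Lieb--Thirring Bounds for Infinitely Many Gaps and the Nevai Conjecture on Homogeneous Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In any gap of a one-dimensional Schr\"odinger operator or Jacobi matrix, we express the best constant in the critical Lieb--Thirring bound through the unperturbed Green's function, up to an absolute factor. For a periodic potential $V_0$, it follows that the bound of Frank and Simon can be summed over all gaps if and only if $\sum n^{-1}|\widehat V_0(n)|^{1/2}<\infty$. We prove the generalized Nevai conjecture for a class of infinite gap sets and show that it is false for general homogeneous sets. On the Cantor set with summable ratios $\eps_k$, it holds if and only if $\sum k\eps_k<\infty$.
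\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Our subject is the eigenvalues that an integrable perturbation creates in the gaps of a one-dimensional operator $H_0$ on $L^2(X)$. We treat two cases together.
\begin{itemize}
\item[(S)] $X=\R$ and $H_0=-d^2/dx^2+V_0$, where $V_0$ is real and $\sup_x\int_x^{x+1}|V_0|<\infty$. The perturbed operator is $H=H_0+V$ with real $V\in L^1(\R)$. We put $v=|V|$.
\item[(J)] $X=\Z$ and $(H_0u)(n)=a_nu(n+1)+b_nu(n)+a_{n-1}u(n-1)$, with bounded $a_n>0$ and $b_n\in\R$. The operator $H$ has parameters $a_n+\delta a_n$, $b_n+\delta b_n$, where $\delta a,\delta b\in\ell^1$. We put $v(n)=|\delta a_{n-1}|+|\delta a_n|+|\delta b_n|$. Integrals over $X$ are sums.
\end{itemize}
A \emph{gap} is a component of $\R\setminus\sigma(H_0)$, and an \emph{edge} is a finite endpoint of a gap. We write $d(\lambda)=\dist(\lambda,\sigma(H_0))$, and $G_\lambda(x,y)$ for the kernel of $R_\lambda=(H_0-\lambda)^{-1}$. Sums over $e$ run over the eigenvalues of $H$ outside $\sigma(H_0)$.

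The first question is when the critical Lieb--Thirring bound
\begin{equation}\label{LT}
\sum_e d(e)^{1/2}\le C\int v
\end{equation}
holds. For $V_0=0$ it is due to Weidl \cite{W}, with the best constant found by Hundertmark, Lieb, and Thomas \cite{HLT}. Free and periodic Jacobi matrices were treated in \cite{HS02} and \cite{DKS}. Frank and Simon \cite{FS} proved \eqref{LT} for finite gap Jacobi matrices. For periodic Schr\"odinger operators they proved it in each single gap, and left open whether the gaps can be summed. Here is the answer.

\begin{theorem}\label{Tper}
Let $V_0$ be real, locally integrable and $\pi$-periodic. Let $\gamma_n$, $n\ge1$, be the $n$th gap (possibly empty), and $\widehat V_0(n)=\pi^{-1}\int_0^\pi V_0e^{-2inx}dx$.

{\rm(a)} The best constant $L_n$ in $\sum_{e\in\gamma_n}d(e)^{1/2}\le L_n\|V\|_1$ obeys
\[
C^{-1}n^{-1}|\gamma_n|^{1/2}\le L_n\le Cn^{-1}|\gamma_n|^{1/2},
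\]
where $C$ depends only on $V_0$.

{\rm(b)} The bound \eqref{LT}, summed over all gaps, holds if
\begin{equation}\label{Four}
\sum_{n\ge1}n^{-1}|\widehat V_0(n)|^{1/2}<\infty.
\end{equation}
If \eqref{Four} fails, then $\sum_e d(e)^{1/2}=\infty$ for some $V\in L^1$.
\end{theorem}

By the Hausdorff--Young and H\"older inequalities, \eqref{Four} holds whenever $V_0\in L^p_{\rm loc}$ for some $p>1$. It fails for $\sum_{n\ge2}\cos(2nx)/\log n$, a classical example of an $L^1$ Fourier series.

The second question comes from Nevai's conjecture. A compact set $\fre\subset\R$ of positive measure is \emph{homogeneous} if, for some $\eta>0$,
\[
|\fre\cap(t-\delta,t+\delta)|\ge\eta\delta\qquad(t\in\fre,\ 0<\delta\le\operatorname{diam}\fre).
\]
Let $\omega$ be its equilibrium measure and $g$ its potential theoretic Green's function with pole at infinity. The isospectral torus $\T$ consists of the two-sided reflectionless Jacobi matrices with spectrum $\fre$. We say that $J_0\in\T$ has the \emph{Nevai property} if every half-line Jacobi matrix whose parameters differ from those of $J_0$ by $\ell^1$ sequences has a spectral measure $\rho'(t)\,dt+d\rho_{\rm s}$ obeying the Szeg\H{o} condition
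\begin{equation}\label{Sz}
\int_\fre\log\rho'\,d\omega>-\infty.
\end{equation}
This property was proved for an interval by Killip and Simon \cite{KS}, for periodic $J_0$ in \cite{DKS}, and for all finite gap sets in \cite{FS}. The eigenvalue bound behind it is
\begin{equation}\label{LTg}
\sum_e g(e)\le C\sum_n v(n).
\end{equation}

For infinitely many gaps, the closest work we know is that of Christiansen and Zinchenko \cite{CZ}, which extends \cite{HS08}. They bound $\sum d(e)^p$ for $p>\frac12$ and $\sum g(e)^p$ for $p>1$. They also give a necessary condition for the endpoint bounds when the gaps accumulate at one point. One of their main examples is the following. Given $\eps_k\in(0,1)$, start from $[0,1]$ and, at step $k\ge1$, delete from each remaining interval its open middle part of relative length $\eps_k$. If $\sum\eps_k<\infty$, the resulting Cantor set is homogeneous. Their bound on $\sum g(e)^p$, $p>1$, holds on this set when $\eps_k\le C2^{-k}$. We reach both endpoints and find the exact conditions.

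\begin{theorem}\label{Tcan}
Let $\fre$ be this Cantor set, with $\sum\eps_k<\infty$, and let $H_0=J_0$ be any element of $\T$.

{\rm(a)} The Nevai property, the bound \eqref{LTg}, and the condition $\sum_k k\eps_k<\infty$ are equivalent.

{\rm(b)} The bound \eqref{LT} holds if and only if $\sum_k(2^k\eps_k)^{1/2}<\infty$.
\end{theorem}

For a general homogeneous set, define
\begin{gather*}
\M(J_0)=\sup_n\sum_\gamma\,\sup_{\lambda\in\gamma}g(\lambda)|G_\lambda(n,n)|,\\
D(b)=\sum_{\gamma\text{ bounded},\ b\notin\bar\gamma}\frac{|\gamma|}{\dist(b,\gamma)},\qquad
I_\gamma=\int_{\R\setminus(\fre\cup\gamma)}\frac{|\gamma|\,dt}{(t-\alpha)(t-\beta)}.
\end{gather*}
The first sum is over all gaps, $b$ is an edge, and $I_\gamma$ is defined for bounded gaps $\gamma=(\alpha,\beta)$.

\begin{theorem}\label{Thom}
Let $\fre$ be homogeneous and $J_0\in\T$.

{\rm(a)} If $\M(J_0)<\infty$, then $J_0$ has the Nevai property, and \eqref{LTg} holds with $C$ an absolute multiple of $\M(J_0)/\eta$.

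{\rm(b)} If $\sup_\gamma I_\gamma<\infty$, the Nevai property conversely implies $\M(J_0)<\infty$.

{\rm(c)} If $D(b)=\infty$ for some edge $b$, the Nevai property fails.
\end{theorem}

\begin{remarks}
1. By (c), the Nevai property fails on the whole torus of the homogeneous set $\{0\}\cup\bigcup_{k\ge0}[4^{-k}/2,4^{-k}]$. All our counterexamples perturb only the diagonal.

2. If every $D(b)$ is finite, so is every $I_\gamma$. One case remains undecided: all $D(b)$ are finite, the $I_\gamma$ are unbounded, and $\M(J_0)=\infty$.
\end{remarks}

These results rest on a bound that needs no eigenfunction expansion and no assumption on the nature of $\sigma(H_0)$.

\begin{theorem}\label{Tmain}
In case {\rm(S)} or {\rm(J)}, let $\gamma$ be a gap, $f\colon\gamma\to[0,\infty)$, and $w\colon X\to(0,\infty)$ continuous. Let $L\in[0,\infty]$ be the best constant such that, for all $H$,
\[
\sum_{e\in\gamma}f(e)\le L\int vw,
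\]
and put
\[
\Lambda=\sup_{\lambda\in\gamma}\,\sup_{x,y\in X}\frac{f(\lambda)|G_\lambda(x,y)|}{\sqrt{w(x)w(y)}}.
\]

{\rm(a)} If $\gamma$ is bounded and $f$ is concave, then $\frac12\Lambda\le L\le232\,\Lambda$. For the upper bound, pairs $x\ne y$ are needed only when $\lambda$ is the midpoint of $\gamma$.

{\rm(b)} If $\gamma$ is unbounded, then $L=\Lambda$, and only pairs $x=y$ are needed.
\end{theorem}

\begin{remarks}
1. For fixed $\lambda$, the kernel $G_\lambda$ is bounded. So the critical bound holds in a given gap if and only if $\sup_x|G_\lambda(x,x)|\le Cd(\lambda)^{-1/2}$ there.

2. Part (b) is a direct extension of the argument of \cite{HLT}. It identifies the best constant in the critical bound below the spectrum of Frank, Simon, and Weidl \cite{FSW}. The main work is in (a), where we make no claim that $232$ is optimal.
\end{remarks}

Section~\ref{s2} collects three counting lemmas, and Section~\ref{s3} proves Theorem~\ref{Tmain}. Section~\ref{s4} specializes to reflectionless operators. Theorems~\ref{Tper}, \ref{Thom}, and \ref{Tcan} are proved in Sections~\ref{s5}, \ref{s6}, and \ref{s7}.

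\section{Three Counting Lemmas}\label{s2}

Let $N(A\in I)$ count the eigenvalues of $A$ in $I$, and let $\nu_1(A)\ge\nu_2(A)\ge\cdots$ be the eigenvalues of a compact $A\ge0$. Put $K_\lambda=v^{1/2}R_\lambda v^{1/2}$. Define the Wronskian by $W_x(u,\psi)=(u'\psi-u\psi')(x)$ in case (S), and by
\[
W_x(u,\psi)=a_x\bigl(u(x)\psi(x+1)-u(x+1)\psi(x)\bigr)
\]
in case (J). For $\lambda$ in a gap there are real solutions $\psi_\pm$ at energy $\lambda$, square integrable at $\pm\infty$, with
\begin{equation}\label{Green}
W(\psi_-,\psi_+)=1,\qquad G_\lambda(x,y)=\psi_-(x)\psi_+(y)\quad(x\le y).
\end{equation}
If $u$ and $\psi$ are solutions at energies $c$ and $\lambda$, then
\begin{equation}\label{Lag}
W_y(u,\psi)-W_x(u,\psi)=(\lambda-c)\int_{(x,y]}u\psi.
\end{equation}
Their Wronskian tends to zero at an end where both are square integrable.

\begin{lemma}\label{LBS}
If $[s,t]$ lies in a gap, then
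\[
N(H\in[s,t])\le N(K_s\le-1)+N(K_t\ge1).
\]
\end{lemma}

\begin{proof}
Put $B_\pm=\frac12(v\pm(H-H_0))$, so that $0\le B_\pm\le v$ and $H=H_0+B_+-B_-$. By \cite[Theorem~1.4]{FS} (see also \cite{P}),
\[
N(H\in(s',t'))\le N(B_+^{1/2}R_{s'}B_+^{1/2}<-1)+N(B_-^{1/2}R_{t'}B_-^{1/2}>1)
\]
whenever $[s',t']$ lies in the gap and $s',t'$ are not eigenvalues of $H_0+B_+$, $H_0-B_-$, or $H$. Since $B_\pm^{1/2}=C_\pm v^{1/2}$ with contractions $C_\pm$, we may replace $B_\pm$ by $v$ on the right. Now let $s'\uparrow s$ and $t'\downarrow t$, using the norm continuity of $K_\lambda$.
\end{proof}

The next lemma is the monotonicity argument of \cite{HLT}, in the form given in \cite{HLW}. For real $s\in L^2(X)$ and nondecreasing $\theta\colon X\to\R$, let $E(s,\theta)$ be the operator with kernel $s(x)e^{-|\theta(x)-\theta(y)|}s(y)$.

\begin{lemma}\label{LHLT}
We have $0\le E(s,\theta)\le tE(s,t\theta)$ for $t\ge1$. If $s_j^2\le\rho\in L^1(X)$, and all $\theta_j$ and $\theta_j-\theta_{j+1}$ are nondecreasing, then
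\[
\sum_j\nu_j(E(s_j,\theta_j))\le\int\rho.
\]
\end{lemma}

\begin{proof}
The formula
\[
E(s,t\theta)=\int_\R|se^{ip\theta}\rangle\langle se^{ip\theta}|\,\frac{t\,dp}{\pi(t^2+p^2)}
\]
gives the first claim, and also $\tr E(s,\theta)=\int s^2$. For the second claim, multiplying on both sides by a contraction does not increase $\nu_j$. So it suffices to treat $E_j=E(\rho^{1/2},\theta_j)$. Let $U_p$ be multiplication by $e^{ip(\theta_j-\theta_{j+1})}$. The monotonicity assumptions give
\[
E_j=\int_\R U_pE_{j+1}U_p^*\,\frac{dp}{\pi(1+p^2)}.
\]
The sum of the $k$ largest eigenvalues is convex and unitarily invariant, so $\sum_{i\le k}\nu_i(E_j)\le\sum_{i\le k}\nu_i(E_{j+1})$. By induction on $k$,
\[
\sum_{j\le k}\nu_j(E_j)\le\sum_{j\le k}\nu_j(E_k)\le\int\rho.\qedhere
\]
\end{proof}

The last lemma uses a partition into intervals, in the spirit of \cite{W}. It replaces the trace norm estimates of \cite{CZ}, which carry a logarithm of the gap length.

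\begin{lemma}\label{Lmid}
Let $c$ lie in a gap and suppose $|G_c(x,y)|\le\sqrt{w(x)w(y)}$. Then $N(\pm K_c>s)\le2s^{-1}\int vw$ for $s>0$.
\end{lemma}

\begin{proof}
Delete $n\le s^{-1}\int vw$ points from $X$ so that $\int_Ivw\le s$ on each remaining interval $I$. Require that $\varphi$ vanish at the deleted points (no condition if $X=\R$). Require also that $\int_Iv^{1/2}\psi_-\varphi=0$ on every interval but the rightmost, with $\psi_-$ taken at energy $c$. These are at most $2n$ linear conditions. By \eqref{Green}, they remove all terms of $\langle\varphi,K_c\varphi\rangle$ that couple different intervals. Hence
\[
|\langle\varphi,K_c\varphi\rangle|\le\sum_I\Bigl(\int_I(vw)^{1/2}|\varphi|\Bigr)^2\le s\|\varphi\|^2,
\]
and the min-max principle applies.
\end{proof}

\section{A Universal Bound in One Gap}\label{s3}

Below the spectrum, $K_\lambda$ has the form $E(s,\theta)$; this representation appears in Davies--Harrell \cite{DH}. In a bounded gap, the solutions oscillate and $K_\lambda$ is indefinite. As in \cite{FS}, we split off a trace class term and compare the rest with a positive model operator. Here the model is built from the solutions at the midpoint of the gap.

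\begin{proposition}\label{Pdom}
Let $(\alpha,\beta)$ be a bounded gap with midpoint $c$. Suppose $|G_c(x,y)|\le\sqrt{w_c(x)w_c(y)}$, where $w_c$ is positive and continuous and $\int vw_c<\infty$. Then, for $c<\lambda<\beta$,
\begin{equation}\label{dom}
K_\lambda\le K_c+2T_\lambda+2E(s_\lambda,\theta_\lambda),
\end{equation}
where
\begin{itemize}
\item[(i)] $T_\lambda\ge0$ and $\tr T_\lambda\le\int vw_c$;
\item[(ii)] $s_\lambda(x)^2\le v(x)\bigl(G_\lambda(x,x)+2w_c(x)\bigr)$;
\item[(iii)] for $x<y$, the quotient $(\theta_\lambda(y)-\theta_\lambda(x))/(\lambda-c)$ is nonnegative and nonincreasing in $\lambda$.
\end{itemize}
The same statement holds for $-H_0$.
\end{proposition}

\begin{proof}
The argument below applies to $-H_0$ after changing the sign of $W$, since \eqref{Green} and \eqref{Lag} then remain valid.

\emph{Step 1: Normalization at $c$.} Let $u_\pm$ be the solutions in \eqref{Green} at energy $c$. Define
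\[
e^{\tau(x)}=\sup_{t\le x}\frac{|u_-(t)|}{\sqrt{w_c(t)}},\qquad p_\pm=e^{\pm\tau}u_\pm.
\]
Neither solution vanishes on a half-line. So the bound on $G_c$ shows that $\tau$ is finite, continuous and nondecreasing, and that
\begin{equation}\label{pbound}
|p_\pm|\le\sqrt{w_c}.
\end{equation}
Let $z=\lambda-c$ and let $\psi_\pm$ be the solutions at $\lambda$. Put $A_\pm(x)=W_x(\psi_\pm,u_+)$ and $B_\pm(x)=W_x(u_-,\psi_\pm)$. These are the coordinates of the Cauchy data of $\psi_\pm$ at $x$ in the basis given by $u_-,u_+$. Thus
\begin{equation}\label{coord}
\psi_\pm=A_\pm u_-+B_\pm u_+,\qquad A_-B_+-A_+B_-=1.
\end{equation}
By \eqref{Lag}, the increments of $A_\pm$ and $B_\pm$ over $(x,y]$ are $-z\int u_+\psi_\pm$ and $z\int u_-\psi_\pm$. Also $B_-(-\infty)=A_+(+\infty)=0$. Put
\[
\xi_\pm=e^\tau A_\pm,\qquad\zeta_\pm=e^{-\tau}B_\pm,\qquad h_\pm=\xi_\pm+\zeta_\pm.
\]
Then \eqref{coord} gives
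\begin{equation}\label{hpsi}
\psi_\pm=\xi_\pm p_-+\zeta_\pm p_+,\quad \xi_-\zeta_+-\xi_+\zeta_-=1,\quad h_+\psi_--h_-\psi_+=p_--p_+.
\end{equation}

\emph{Step 2: A positive kernel.} The bounded operator $Q=z+z^2R_\lambda$ satisfies $R_\lambda-R_c=R_cQR_c$. It vanishes at $\lambda=c$, and its $\lambda$-derivative is $(1+zR_\lambda)^2$. So $Q$ is nonnegative and increases with $\lambda$. Write $[\varphi,\varphi']=\langle\varphi,Q\varphi'\rangle$.

Let $\ell_x=u_-1_{(-\infty,x]}$ and $r_x=u_+1_{(x,\infty)}$. We claim that
\begin{align*}
(1+zR_\lambda)\ell_x&=B_+(x)\psi_-1_{(-\infty,x]}+B_-(x)\psi_+1_{(x,\infty)},\\
(1+zR_\lambda)r_x&=A_+(x)\psi_-1_{(-\infty,x]}+A_-(x)\psi_+1_{(x,\infty)}.
\end{align*}
At $t>x$, the first line is immediate from \eqref{Green}. At $t\le x$, its left side is
\[
u_-(t)+\psi_+(t)B_-(t)+\psi_-(t)\bigl(B_+(x)-B_+(t)\bigr),
\]
and $u_-=\psi_-B_+-\psi_+B_-$ by \eqref{coord}. The second line follows in the same way from $u_+=\psi_+A_--\psi_-A_+$. One more integration gives, for $x\le y$,
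\begin{equation}\label{gram}
\begin{aligned}
{}[\ell_x,\ell_y]&=B_-(x)B_+(y),&[\ell_x,r_y]&=B_-(x)A_+(y),\\
[r_x,r_y]&=A_-(x)A_+(y),&[r_x,\ell_y]&=A_-(x)B_+(y)-1.
\end{aligned}
\end{equation}
The vectors $\phi_x=e^{-\tau(x)}\ell_x+e^{\tau(x)}r_x$ do not depend on $\lambda$. By \eqref{gram},
\begin{equation}\label{kern}
k(x,y):=[\phi_x,\phi_y]+e^{-|\tau(x)-\tau(y)|}=h_-(x)h_+(y)\qquad(x\le y).
\end{equation}
Both summands are positive semidefinite kernels. The diagonal $k(x):=k(x,x)$ is at least $1$ and is nondecreasing in $\lambda$. In particular, $h_\pm$ never vanish. So $k(x,y)$ is nonzero, continuous in $\lambda$, and positive in the limit $\lambda\downarrow c$. It is therefore positive, and we may take $h_\pm>0$. With $\theta_\lambda=\frac12\log(h_-/h_+)$,
\[
k(x,y)=\sqrt{k(x)k(y)}\,e^{-(\theta_\lambda(y)-\theta_\lambda(x))}\qquad(x\le y).
\]
Since $k(x,y)^2\le k(x)k(y)$, the function $\theta_\lambda$ is nondecreasing.

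\emph{Step 3: The splitting.} Put $q=\psi_-/h_-$. Since $G_c(x,\cdot)=u_+(x)\ell_x+u_-(x)r_x$, \eqref{hpsi} gives
\[
G_c(x,\cdot)=q\phi_x+\chi_x,\qquad
\chi_x=\frac{p_+-p_-}{h_-}\bigl(\xi_-e^{-\tau}\ell_x-\zeta_-e^{\tau}r_x\bigr),
\]
with all coefficients evaluated at $x$. By \eqref{gram}, the vector in parentheses has squared $Q$-norm
\[
\xi_-^2\zeta_-\zeta_+-2\xi_-\zeta_-^2\xi_++\zeta_-^2\xi_-\xi_+=\xi_-\zeta_-.
\]
So $\xi_-\zeta_-\ge0$, and $q$ is a convex combination of $p_-$ and $p_+$. Now \eqref{pbound} and \eqref{hpsi} give
\begin{gather*}
[\chi_x,\chi_x]=(p_+-p_-)^2\frac{\xi_-\zeta_-}{(\xi_-+\zeta_-)^2}\le w_c,\\
q^2k=q\,h_+\psi_-=G_\lambda(x,x)+q(p_--p_+)\le G_\lambda(x,x)+2w_c.
\end{gather*}
Let $T_\lambda$ have kernel $v(x)^{1/2}[\chi_x,\chi_y]v(y)^{1/2}$, and let $s_\lambda=q\sqrt{vk}$. Then (i) and (ii) hold. For compactly supported $\varphi\in L^2$, the number $\langle\varphi,(K_\lambda-K_c)\varphi\rangle$ is the squared $Q$-norm of $\int\varphi v^{1/2}(q\phi_x+\chi_x)\,dx$. The inequality $[a+b,a+b]\le2[a,a]+2[b,b]$ and \eqref{kern} now give \eqref{dom}.

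\emph{Step 4: Monotonicity.} In case (S), $h_\pm$ are continuous and locally of bounded variation, with
\[
dh_\pm=(\xi_\pm-\zeta_\pm)\,d\tau+z\psi_\pm(p_--p_+)\,dx.
\]
By \eqref{hpsi},
\[
2k\,d\theta_\lambda=h_+dh_--h_-dh_+=2\,d\tau+z(p_--p_+)^2dx.
\]
Since $k$ is nondecreasing in $\lambda$, the measure $d\theta_\lambda/z$ is nonincreasing in $\lambda$.

In case (J), put $\Delta=\theta_\lambda(x+1)-\theta_\lambda(x)$. Then
\[
\Omega:=h_+(x)h_-(x+1)-h_-(x)h_+(x+1)=2\sqrt{k(x)k(x+1)}\,\sinh\Delta.
\]
We have
\[
h_\pm(x+1)=e^{\tau(x+1)}A_\pm(x)+e^{-\tau(x+1)}B_\pm(x)+z\,\bigl(\psi_\pm(p_--p_+)\bigr)(x+1),
\]
and $\psi_\pm(x+1)=A_\pm(x)u_-(x+1)+B_\pm(x)u_+(x+1)$. So $h_\pm(x)$ and $h_\pm(x+1)$ are linear forms in $(A_\pm(x),B_\pm(x))$. The coefficients of the first are independent of $z$, and those of the second are affine in $z$. By \eqref{coord},
\[
\Omega=2\sinh\bigl(\tau(x+1)-\tau(x)\bigr)+z\,\Omega_1,
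\]
with $\Omega_1$ independent of $z$. Thus $\Omega/z\ge0$ is nonincreasing in $\lambda$, and so is $(\sinh\Delta)/z$. Since $t\sinh\Delta\le\sinh(t\Delta)$ for $t\ge1$, the same holds for $\Delta/z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
\emph{Upper bound in} (a). We may assume $f\not\equiv0$, $\Lambda=1$, and $m=\int vw<\infty$. Let $\gamma=(c-Z,c+Z)$. Concavity gives $f\le2f(c)$. Put $w_c=w/f(c)$ and $m_c=m/f(c)$. For $\lambda\in(c,c+Z)$, Lemma~\ref{LBS}, \eqref{dom}, and the min-max principle give
\begin{align*}
N(H\in[c,\lambda])\le{}&N(K_c\le-1)+N(K_c>\tfrac14)+N(2T_\lambda>\tfrac14)\\
&+N(E(s_\lambda,\theta_\lambda)\ge\tfrac14).
\end{align*}
By Lemma~\ref{Lmid} and (i), the first three terms are at most $2m_c$, $8m_c$, and $8m_c$. Their sum is therefore at most $n_0=\lfloor18m_c\rfloor$.

Let $e_1\le e_2\le\cdots$ be the eigenvalues in $[c,c+Z)$. Put
\[
\lambda_j=\max(e_{n_0+j},\,c+Z/2),\qquad t_j=Z/(\lambda_j-c)\in(1,2].
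\]
Then $\nu_j(E(s_{\lambda_j},\theta_{\lambda_j}))\ge\frac14$. By the first part of Lemma~\ref{LHLT},
\[
f(\lambda_j)\le8\,\nu_j\bigl(E(f(\lambda_j)^{1/2}s_{\lambda_j},\,t_j\theta_{\lambda_j})\bigr).
\]
By (ii), $f(\lambda_j)s_{\lambda_j}^2\le5vw$. By (iii), the second part of Lemma~\ref{LHLT} applies to the functions $t_j\theta_{\lambda_j}$. So $\sum f(\lambda_j)\le40m$. Concavity also gives $f(e_{n_0+j})\le2f(\lambda_j)$. Hence
\[
\sum_jf(e_j)\le2f(c)n_0+80m\le116m.
\]
The lower half of the gap is handled in the same way, using Proposition~\ref{Pdom} for $-H_0$.

\emph{Upper bound in} (b). In case (J), $-H_0$ is equivalent to a Jacobi matrix under multiplication by $(-1)^n$. So we may assume that $\gamma$ lies below the spectrum. Then $R_\lambda\ge0$, and $G(x):=G_\lambda(x,x)$ is positive and increasing in $\lambda$. The Schwarz inequality shows that only $x=y$ matters in $\Lambda$, and that $\theta_\lambda=\frac12\log(\psi_-/\psi_+)$ is nondecreasing. Thus $K_\lambda=E(s_\lambda,\theta_\lambda)$ with $s_\lambda=\operatorname{sgn}(\psi_-)\sqrt{vG}$. In the two cases, the Wronskian relation reads
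\[
2G\theta_\lambda'=1,\qquad
2a_x\sqrt{G(x)G(x+1)}\,\sinh\bigl(\theta_\lambda(x+1)-\theta_\lambda(x)\bigr)=1.
\]
So the increments of $\theta_\lambda$ decrease with $\lambda$. Let $e_1\le e_2\le\cdots$ be the eigenvalues in $\gamma$. Since $H\ge H_0-v$, the Birman--Schwinger principle gives $\nu_j(K_{e_j})\ge1$. By Lemma~\ref{LHLT},
\[
\sum f(e_j)\le\sum\nu_j(f(e_j)K_{e_j})\le\Lambda\int vw.
\]

\emph{Lower bounds.} Fix $\lambda,x,y$ with $G_\lambda(x,y)\ne0$. Let $U=w^{-1}\sum_{t\in\{x,y\}}j_t$. Here $j_t=\delta_t$ in case (J), and $j_t$ is the $L^1$-normalized indicator of a shrinking interval about $t$ in case (S). Then $U^{1/2}R_\lambda U^{1/2}$ has an eigenvalue $\kappa$ with
\[
|\kappa|\ge|G_\lambda(x,y)|/\sqrt{w(x)w(y)}-o(1),
\]
and $\lambda$ is an eigenvalue of $H_0-U/\kappa$. So $f(\lambda)|\kappa|\le L\int Uw$. The last integral is $1$ if $x=y$ and $2$ otherwise.
\end{proof}

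\section{Reflectionless Operators}\label{s4}

For nonreal $\lambda$, put $m_\pm=\psi_\pm'(x)/\psi_\pm(x)$ in case (S) and $m_\pm=-a_x\psi_\pm(x+1)/\psi_\pm(x)$ in case (J). The operator $H_0$ is \emph{reflectionless} if $m_+(t+i0)=\overline{m_-(t+i0)}$ for a.e.\ $t\in\sigma(H_0)$. This condition is independent of $x$ and holds for periodic operators; see \cite{SY,Te} for background. For such operators only the diagonal of $G_\lambda$ is needed.

\begin{theorem}\label{Trefl}
Let $H_0$ be reflectionless and $\gamma=(c-Z,c+Z)$ a gap with
\[
\eta_\gamma:=Z\int_{\sigma(H_0)}\frac{dt}{(t-c)^2}>0.
\]
Let $f\ge0$ be concave on $\gamma$, and let $w>0$ be continuous with $f(\lambda)|G_\lambda(x,x)|\le w(x)$ for all $\lambda\in\gamma$, $x\in X$. Then
\[
\sum_{e\in\gamma}f(e)\le\frac{16\cdot232}{\eta_\gamma}\int vw.
\]
\end{theorem}

\begin{proof}
Fix $x$. Let $\Psi_\pm=\psi_\pm(x)(1,m_\pm)$ be the Cauchy data, and put $N_-=\int_{(-\infty,x]}\psi_-^2$ and $N_+=\int_{(x,\infty)}\psi_+^2$. For $\xi\in\R^2\setminus\{0\}$, the quadratic form of the Weyl matrix,
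\[
F(\lambda)=(\xi\cdot\Psi_-)(\xi\cdot\Psi_+)=\frac{(\xi_1+\xi_2m_-)(\xi_1+\xi_2m_+)}{m_--m_+},
\]
is a Herglotz function, analytic across $\gamma$. Its boundary values are purely imaginary and nonzero a.e.\ on $\sigma(H_0)$. With a dot for $\partial_\lambda$, \eqref{Lag} gives $\dot m_\pm=\pm N_\pm/\psi_\pm(x)^2$. So on $\gamma$,
\begin{equation}\label{Fdot}
\dot F=N_-(\xi\cdot\Psi_+)^2+N_+(\xi\cdot\Psi_-)^2.
\end{equation}
From now on evaluate at $\lambda=c$, and choose $\xi$ with $\xi\cdot\Psi_\pm=N_\pm^{1/2}$. Then $F(c)>0$, and the Herglotz representation of $\log F$ gives
\[
2\sqrt{N_-N_+}=\frac{\dot F(c)}{F(c)}=\frac1\pi\int\frac{\arg F(t+i0)}{(t-c)^2}\,dt\ge\frac{\eta_\gamma}{2Z}.
\]
Next use \eqref{Fdot} with $\xi=(1,0)$. For $x\le y$, it gives $\psi_-(x)^2\le\dot G_c(x,x)/N_+(x)$ and $\psi_+(y)^2\le\dot G_c(y,y)/N_-(x)$, because $N_-(y)\ge N_-(x)$. Therefore
\[
|G_c(x,y)|\le\frac{4Z}{\eta_\gamma}\sqrt{\dot G_c(x,x)\dot G_c(y,y)}.
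\]
By the spectral theorem, $\dot G_\lambda(x,x)$ is convex on $\gamma$. Also $f(c\pm Z/2)\ge f(c)/2$. Hence
\[
Zf(c)\dot G_c(x,x)\le f(c)\bigl(G_{c+Z/2}(x,x)-G_{c-Z/2}(x,x)\bigr)\le4w(x).
\]
Thus $f(c)|G_c(x,y)|\le16\eta_\gamma^{-1}\sqrt{w(x)w(y)}$. Since $\eta_\gamma\le2$, Theorem~\ref{Tmain}(a) completes the proof.
\end{proof}

For the converse statements we use the following lemma. Write $\Sigma_f(H)=\sum_ef(e)$.

\begin{lemma}\label{Lglue}
Let $H_0$ be a periodic Schr\"odinger operator or an almost periodic Jacobi matrix. Let $f\ge0$ be continuous on $\R$ and zero on $\sigma(H_0)$. Suppose $\Sigma_f(H_0+V)<\infty$ for every real $V\in L^1(X)$ supported in $(0,\infty)$. Then there are $C,\delta>0$ such that, for all $x\in X$ and $0<t\le\delta$,
\begin{equation}\label{level}
\sum_{\lambda\in\R\setminus\sigma(H_0):\ |G_\lambda(x,x)|=1/t}f(\lambda)|G_\lambda(x,x)|\le C.
\end{equation}
Consequently, with limits taken within the gaps,
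\begin{equation}\label{edges}
\sum_{b\text{ edge}}\liminf_{\lambda\to b}f(\lambda)|G_\lambda(x,x)|\le C.
\end{equation}
\end{lemma}

\begin{proof}
We claim that for some $k$, $\Sigma_f(H_0+V)\le4^k\|V\|_1$ for all compactly supported $V$ with $\|V\|_1\le2^{-k}$. If not, choose a violating $V_k$ for each $k$. Take finitely many of the (simple) eigenvalues $e_i$ of $H_0+V_k$, with $f(e_i)>0$ and $\sum f(e_i)>4^k\|V_k\|_1$. Choose $r>0$ so that the intervals $[e_i-r,e_i+r]$ are disjoint and $f\ge f(e_i)/2$ on them. Cutting off the eigenfunctions gives compactly supported unit vectors $\varphi_i$ with $\|(H_0+V_k-e_i)\varphi_i\|<r/2$. Fix a bounded window containing a neighborhood of radius $2$ of their supports and of that of $V_k$.

There are arbitrarily large translations that change $H_0$ by less than $r/2$ in norm. Use them to place $N_k=\lceil2^{-k}/\|V_k\|_1\rceil$ copies of $V_k$ in $(0,\infty)$. Do this for every $k$, keeping all windows disjoint. The resulting $V$ has $\|V\|_1\le2\sum2^{-k}$. On the span of the $N_k$ translates of $\varphi_i$, we have $\|(H_0+V-e_i)\varphi\|\le r\|\varphi\|$. So $H_0+V$ has at least $N_k$ eigenvalues in $[e_i-r,e_i+r]$. Thus $\Sigma_f(H_0+V)\ge2^{k-1}$ for all $k$, a contradiction.

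The points in \eqref{level} are eigenvalues of $H_0\pm t\delta_x$, so the claim gives \eqref{level}. In case (S), we approximate $\delta_x$ by normalized indicators and use norm resolvent convergence. If the lower limit at an edge $b$ is positive, then $|G_\lambda(x,x)|\to\infty$ there. So a solution of $|G_\lambda(x,x)|=1/t$ tends to $b$ as $t\downarrow0$, and Fatou's lemma gives \eqref{edges}.
\end{proof}

\section{Periodic Schr\"odinger Operators: All Gaps}\label{s5}

\begin{proof}[Proof of Theorem~\ref{Tper}]
Write $\gamma_n=(\alpha_n,\beta_n)$ and $E_0=\inf\sigma(H_0)$. We first recall where the gaps lie. At energy $k^2\ge1$, the Pr\"ufer angle obeys $\phi'=k-k^{-1}V_0\sin^2\phi$. The energy lies in $[\alpha_n,\beta_n]$ exactly when $\phi(\pi)=\phi(0)+n\pi$ for some $\phi(0)$. For large $n$, each initial value $\vartheta$ admits such a $k$, by continuity. Any such $k$ has $k=n+O(1/n)$ and $\phi(x)=nx+\vartheta+O(1/n)$. Hence, uniformly in $\vartheta$,
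\[
k^2=n^2+\frac2\pi\int_0^\pi V_0(x)\sin^2(nx+\vartheta)\,dx+O(1/n).
\]
Taking extremes in $\vartheta$,
\begin{equation}\label{gapas}
\alpha_n,\beta_n=n^2+\widehat V_0(0)\mp|\widehat V_0(n)|+O(1/n).
\end{equation}
So \eqref{Four} is equivalent to $\sum n^{-1}|\gamma_n|^{1/2}<\infty$. Also, the gap lengths are bounded above and the band lengths are bounded below. Hence $\inf\eta_{\gamma_n}>0$ over the open gaps.

The exponential Herglotz representation of $G_\lambda(x,x)$ gives the standard formula (cf.\ \cite{Cr})
\[
|G_\lambda(x,x)|=\frac1{2\sqrt{|\lambda-E_0|}}\prod_{j\ge1}\frac{|\lambda-\mu_j(x)|}{\sqrt{|\lambda-\alpha_j||\lambda-\beta_j|}},\qquad\mu_j(x)\in[\alpha_j,\beta_j].
\]
For real $\lambda\notin[\alpha_j,\beta_j]$, the $j$th factor lies between the two numbers $(1+|\gamma_j|/\dist(\lambda,\gamma_j))^{\pm1/2}$; it equals $1$ for an empty gap. By \eqref{gapas}, $\sum_{j\ne n}|\gamma_j|/\dist(\gamma_n,\gamma_j)\le C\sum_{j\ne n}|j^2-n^2|^{-1}\le C'$. So on an open gap $\gamma_n$,
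\[
|G_\lambda(x,x)|\asymp\frac{|\lambda-\mu_n(x)|}{n\sqrt{(\lambda-\alpha_n)(\beta_n-\lambda)}},
\]
with constants depending only on $V_0$. It follows that $d(\lambda)^{1/2}|G_\lambda(x,x)|\le C|\gamma_n|^{1/2}/n$ on $\gamma_n$. At the edge farther from $\mu_n(x)$, the lower limit of this quantity is at least $C^{-1}|\gamma_n|^{1/2}/n$. Theorem~\ref{Trefl} and the lower bound in Theorem~\ref{Tmain}(a) now give (a).

For $\lambda<E_0$ the product is bounded, so Theorem~\ref{Tmain}(b) controls the eigenvalues there. Summing (a) then shows that \eqref{Four} implies \eqref{LT}. Conversely, if $\sum d(e)^{1/2}<\infty$ for all $V\in L^1$, then \eqref{edges} gives $\sum n^{-1}|\gamma_n|^{1/2}<\infty$.
\end{proof}

\section{The Nevai Conjecture on Homogeneous Sets}\label{s6}

Let $\fre$ be homogeneous, with convex hull $[E_-,E_+]$, and let $J_0\in\T$. We use the following known facts.
\begin{itemize}
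\item[(F1)] The function $g$ is continuous, zero on $\fre$, concave on bounded gaps, and monotone on unbounded ones. The Parreau--Widom sum $\sum_{\gamma\text{ bounded}}\max_\gamma g$ is finite. See \cite{Ch1,SY}.
\item[(F2)] The matrix $J_0$ is almost periodic, with density of states $\omega$. Its ratios $a_1\cdots a_n/\operatorname{cap}(\fre)^n$ are bounded away from $0$ and $\infty$. See \cite{SY,Ch2}.
\item[(F3)] Suppose a half-line Jacobi matrix has essential spectrum $\fre$, and its ratios are bounded away from $0$ and $\infty$. Then \eqref{Sz} holds if and only if $\sum g(e)<\infty$. The ``if'' part is due to Christiansen \cite[Theorem~2]{Ch1}. For ``only if'' see Alpan--Zinchenko \cite[Theorem~3.1(a)]{AZ}. They take densities relative to $\omega$, which gives an equivalent condition on Parreau--Widom sets.
\item[(F4)] For each $n$ there are $\mu_\gamma\in\bar\gamma$ such that, for $\lambda\notin\fre$,
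\[
|G_\lambda(n,n)|=\frac1{\sqrt{|\lambda-E_-||\lambda-E_+|}}\prod_{\gamma=(\alpha,\beta)\text{ bounded}}\frac{|\lambda-\mu_\gamma|}{\sqrt{|\lambda-\alpha||\lambda-\beta|}}.
\]
The same formula gives $|g'(\lambda)|$ when $\mu_\gamma$ is the critical point $c_\gamma$ of $g$ in $\gamma$. See \cite{SY,CZ}.
\end{itemize}

Let $f$ be $g$, or $d^{1/2}$ restricted to finitely many bounded gaps. Consider selfadjoint $A,B$ of norm at most $\rho$, with essential spectra contained in $\fre$. Their eigenvalue counts in a subinterval of a gap differ by at most $\operatorname{rank}(A-B)$. Apply this to the intervals $\gamma\cap\{f>s\}$ and integrate in $s$. This gives
\begin{equation}\label{rank}
\tr f(A)\le\tr f(B)+C_f\operatorname{rank}(A-B),\qquad C_f=\sum_\gamma\sup_{\gamma\cap[-\rho,\rho]}f<\infty.
\end{equation}
Cutting a Jacobi matrix at one bond is a rank two perturbation. So, by (F2) and (F3), \emph{the Nevai property holds if and only if $\Sigma_g(H)<\infty$ for every $\ell^1$ perturbation $H$ of the two-sided $J_0$ supported in $n\ge1$.}

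On a bounded gap $\gamma=(\alpha,\beta)$, write the two formulas in (F4) as
\[
|G_\lambda(n,n)|=\frac{|\lambda-\mu_\gamma|\,\Phi(\lambda)}{\sqrt{(\lambda-\alpha)(\beta-\lambda)}},\qquad
|g'(\lambda)|=\frac{|\lambda-c_\gamma|\,\Phi_*(\lambda)}{\sqrt{(\lambda-\alpha)(\beta-\lambda)}}.
\]
The factors multiplying $\Phi$ and $\Phi_*$ are at most $(2|\gamma|/d(\lambda))^{1/2}$. Integrating $g'$ from the nearer edge, we obtain
\begin{equation}\label{gG}
\sup_\gamma g|G_\lambda(n,n)|\le4|\gamma|\sup_\gamma\Phi\,\sup_\gamma\Phi_*.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thom}{\rm(a), (b)}]
(a) For a gap of half-length $Z$, homogeneity gives $|\fre\cap[\beta,\beta+Z]|\ge\eta Z$. Hence $\eta_\gamma\ge\eta/4$. Take $f=g$ and $w(n)=\sup_\gamma g|G_\lambda(n,n)|$. Apply Theorem~\ref{Trefl} in the bounded gaps and Theorem~\ref{Tmain}(b) in the other two. Summing over gaps gives \eqref{LTg}, and so the Nevai property.

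(b) By the Nevai property, Lemma~\ref{Lglue} applies with $f=g$. In the unbounded gaps, \eqref{level} bounds $g|G_\lambda(n,n)|$ wherever $|G_\lambda(n,n)|\ge1/\delta$. Elsewhere this product is at most $g\min(1/\delta,1/d)$, which is bounded.

On a bounded gap, (F4) gives
\[
|(\log\Phi)'(\lambda)|\le\frac12\int_{\R\setminus(\fre\cup\gamma)}\frac{dt}{(t-\lambda)^2},
\]
and likewise for $\Phi_*$. So $\log\Phi$ and $\log\Phi_*$ have variation at most $I_\gamma/2$ on $\gamma$. Since $\int_\gamma g'=0$, the point $c_\gamma$ is the mean of $\lambda$ for the weight $\Phi_*(\lambda)((\lambda-\alpha)(\beta-\lambda))^{-1/2}$. Its distance from each edge is therefore at least $e^{-I_\gamma/2}|\gamma|/2$. Now
\[
\lim_{\lambda\uparrow\beta}g|G_\lambda(n,n)|=\frac{2(\beta-c_\gamma)(\beta-\mu_\gamma)}{|\gamma|}\,\Phi(\beta)\Phi_*(\beta),
\]
and similarly at $\alpha$. The two limits add up to at least $e^{-3I_\gamma/2}|\gamma|\sup\Phi\sup\Phi_*$. Together with \eqref{gG} and \eqref{edges}, this gives $\M(J_0)<\infty$.
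\end{proof}

For (c) we use long, low steps as test perturbations. With $f$ as in \eqref{rank}, put
\[
\Theta_f(s)=\int f(t+s)\,d\omega(t).
\]

\begin{lemma}\label{Lstep}
There is a constant $C$ with the following property. For $|s|\le1$ and $N\ge1$, there are intervals $B\subset\Z$ of length $N$, arbitrarily far to the right, such that
\[
\Sigma_f(J_0+V)\ge N\Theta_f(s)-C
\]
whenever $V\in\ell^1$, $\|V\|_\infty\le1$, and $V=s$ on $B$.
\end{lemma}

\begin{proof}
Let $J_B$ be the truncation of $J_0$ to $B$, and take $\rho=\|J_0\|+1$ in \eqref{rank}. Fix $m$. By (F2),
\[
M^{-1}\tr f(J_{(m,m+MN]}+s)\to N\Theta_f(s)\qquad(M\to\infty).
\]
Cutting this matrix into $M$ blocks of length $N$ is a perturbation of rank at most $2M$. So for large $M$, one block has $\tr f(J_B+s)\ge N\Theta_f(s)-2C_f-1$. Decoupling this block from the rest of $J_0+V$ costs at most $4C_f$.
\end{proof}

To bound $\Theta_f$ from below, fix a bounded gap $\gamma$. Let $\fre'\supset\fre$ be $[E_-,E_+]$ with finitely many gaps of $\fre$ removed, including $\gamma$. Let $b$ be an edge of $\gamma$ at distance at least $|\gamma|/2$ from the critical point of $g_{\fre'}$ in $\gamma$. Near $b$, both $|g_{\fre'}'|$ and $\pi\,d\omega_{\fre'}/dt$ are given by the finite product in (F4). So both are asymptotic to $\kappa_\gamma|t-b|^{-1/2}$, for some $\kappa_\gamma>0$.

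We have $g\ge g_{\fre'}$, and $\omega\ge\omega_{\fre'}$ on $\fre$. Let $s>0$ be small and $F=\fre\cap[b-s/2,b+s/2]$. By homogeneity, $\omega(F)\ge\eta\kappa_\gamma\sqrt s/(2\pi)$. One of the sets $F\pm s$ lies in $\gamma$, and on it $d\ge s/2$ and $g\ge\kappa_\gamma\sqrt s$. For finitely many gaps the sets $F$ are eventually disjoint, and each gap may use its own $\fre'$. Therefore
\begin{equation}\label{Thg}
\liminf_{s\downarrow0}\frac{\Theta_g(s)+\Theta_g(-s)}s\ge\frac\eta{2\pi}\sum_\gamma\kappa_\gamma^2.
\end{equation}
If $f$ is $d^{1/2}$ restricted to a finite family $\mathcal F$ of bounded gaps, the same argument gives
\begin{equation}\label{Thd}
\liminf_{s\downarrow0}\frac{\Theta_f(s)+\Theta_f(-s)}s\ge\frac\eta{3\pi}\sum_{\gamma\in\mathcal F}\kappa_\gamma.
\end{equation}
When only $\gamma$ is removed, (F4) gives
\begin{equation}\label{kap}
\kappa_\gamma^2\ge\frac{|\gamma|}{4(b-E_-)(E_+-b)}.
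\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thom}{\rm(c)}]
Let $D(b_0)=\infty$. We claim that, for gaps not adjacent to $b_0$, we can arrange
\[
\kappa_\gamma^2\ge c_0\frac{|\gamma|}{|b-b_0|}\ge c_0\frac{|\gamma|}{\dist(b_0,\gamma)+|\gamma|},
\]
with $c_0>0$ independent of $\gamma$. If $b_0=E_\pm$, this follows from \eqref{kap}. Otherwise $b_0$ is an edge of a bounded gap $\gamma_0$, and we remove both $\gamma$ and $\gamma_0$. Let $c'$ be the critical point of $g_{\fre'}$ in $\gamma_0$. Then
\[
g(c')\ge g_{\fre'}(c')\ge\max_{\gamma_0}g_{[E_-,E_+]\setminus\gamma_0}>0.
\]
So $c'$ stays in a fixed compact subset of $\gamma_0$, and (F4) gives the claim.

It follows that $\sum\kappa_\gamma^2=\infty$. By \eqref{Thg}, there are $s_k$ with $0<|s_k|\le2^{-k}$ and $\Theta_g(s_k)\ge4^k|s_k|$. Use Lemma~\ref{Lstep} to choose disjoint intervals $B_k\subset[1,\infty)$ of length $\lceil2^{-k}/|s_k|\rceil$. Then $V=\sum s_k1_{B_k}$ lies in $\ell^1$, while $\Sigma_g(J_0+V)\ge2^k-C$ for every $k$.
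\end{proof}

The same estimates give conditions that involve only the set. For a bounded gap $\gamma=(\alpha,\beta)$, put
\[
P_\gamma=\frac1{(\alpha-E_-)(E_+-\beta)}\prod_{\gamma'\ne\gamma\text{ bounded}}\Bigl(1+\frac{|\gamma'|}{\dist(\gamma,\gamma')}\Bigr).
\]

\begin{proposition}\label{Pgeo}
Let $\fre$ be homogeneous and $J_0\in\T$. The sums below are over bounded gaps.

{\rm(a)} If $\sum|\gamma|P_\gamma<\infty$, then $\M(J_0)<\infty$.

{\rm(b)} If $\sum(|\gamma|P_\gamma)^{1/2}<\infty$, then \eqref{LT} holds.

{\rm(c)} If \eqref{LT} holds, then $\sum|\gamma|^{1/2}<\infty$.
\end{proposition}

\begin{proof}
In (a) and (b), $D(E_\pm)<\infty$. So in the unbounded gaps, (F4) bounds $|G_\lambda(n,n)|$ and $|g'|$ by $C|(\lambda-E_-)(\lambda-E_+)|^{-1/2}$. Thus $g|G_\lambda(n,n)|$ and $d^{1/2}|G_\lambda(n,n)|$ are uniformly bounded there. On a bounded gap, $\Phi,\Phi_*\le P_\gamma^{1/2}$. Now (a) follows from \eqref{gG}. For (b), use $d^{1/2}|G_\lambda(n,n)|\le(2|\gamma|P_\gamma)^{1/2}$ together with Theorems~\ref{Trefl} and \ref{Tmain}(b).

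For (c), take $V=s1_B$ in Lemma~\ref{Lstep} and let $N\to\infty$. This gives $\Theta_f(s)\le C|s|$, with the constant of \eqref{LT}, for every finite $\mathcal F$. Then apply \eqref{Thd} and \eqref{kap}.
\end{proof}

\section{Cantor Sets}\label{s7}

Let $\fre$ be as in Theorem~\ref{Tcan}. After step $k$ there remain $2^k$ intervals of length $l_k=2^{-k}\prod_{i\le k}(1-\eps_i)\asymp2^{-k}$. Each contains at least the proportion $\prod_i(1-\eps_i)>0$ of its length in $\fre$, so $\fre$ is homogeneous. There are $2^{k-1}$ gaps of generation $k$, each of length $\eps_kl_{k-1}$.

\begin{lemma}\label{Lcan}
If $\sum k\eps_k<\infty$, the sum of $P_\gamma$ over generation $k$ is at most $Ck2^k$. If also $\sum\eps_k^{1/2}<\infty$, the sum of $P_\gamma^{1/2}$ over generation $k$ is at most $C2^k$.
\end{lemma}

\begin{proof}
A gap $\gamma$ of generation $m+1$ is the middle part of an interval with binary address $s_1\dots s_m$. For $i\le m$, let $\gamma_i$ be the middle gap of the interval $s_1\dots s_{i-1}$. Among the other gaps of any generation $i$, the $j$th on either side of $\gamma$ is at distance at least $jl_i$. So all gaps other than the $\gamma_i$ contribute a factor at most $\exp(C\sum i\eps_i)$ to $P_\gamma$. This settles $m=0$.

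For $m\ge1$, split the address into maximal runs of equal digits. If the first run has length $r_0$, then $\dist(\gamma,\{0,1\})\ge l_{r_0+1}$. If a later run starts at position $i+1$ and has length $r$, then $\dist(\gamma,\gamma_i)\ge l_{i+r+1}$. For all other $i\le m$, $\dist(\gamma,\gamma_i)\ge l_{i+1}$. Hence
\[
P_\gamma\le C\,2^{r_0}\prod_{\text{later runs}}(1+C\eps_i2^r).
\]
An address is determined by its first digit and its run lengths. Let $p\in\{\frac12,1\}$, and sum according to where the last run starts. This gives $\sum P_\gamma^p\le C2^mU_m$, where
\[
U_m=2^{-(1-p)m}+\sum_{i=1}^{m-1}U_i\bigl(2^{i-m}+C\eps_i^p\,2^{(1-p)(i-m)}\bigr).
\]

For $p=1$, put $S_m=1+C\sum_{i<m}\eps_iU_i$. Then $U_m\le S_m+\max_{i<m}U_i$, so $U_m\le mS_m$. Therefore $S_{m+1}\le(1+Cm\eps_m)S_m$. So $S_m$ is bounded and $U_m\le Cm$.

For $p=\frac12$, we have $U_m\le2^{-m/2}+(1+\delta_m)\max_{i<m}U_i$, where $\delta_m=C\sum_{i<m}\eps_i^{1/2}2^{(i-m)/2}$. Since $\sum\delta_m<\infty$, the sequence $U_m$ is bounded.
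\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcan}]
(a) If $\sum k\eps_k<\infty$, Lemma~\ref{Lcan} gives $\sum|\gamma|P_\gamma<\infty$. Proposition~\ref{Pgeo}(a) and Theorem~\ref{Thom}(a) then give \eqref{LTg}. As shown after \eqref{rank}, \eqref{LTg} implies the Nevai property. Finally, the $j$th gap of generation $k$ lies in $[0,4j2^{-k}]$. So
\[
D(0)\ge C^{-1}\sum_k\eps_k\sum_{j\le2^{k-1}}\frac1j\ge C'^{-1}\sum_kk\eps_k.
\]
By Theorem~\ref{Thom}(c), the Nevai property forces this sum to be finite.

(b) We have $\sum|\gamma|^{1/2}\asymp\sum(2^k\eps_k)^{1/2}$, so necessity is Proposition~\ref{Pgeo}(c). If this sum is finite, both parts of Lemma~\ref{Lcan} apply, and $\sum(|\gamma|P_\gamma)^{1/2}\le C\sum(2^k\eps_k)^{1/2}$. Proposition~\ref{Pgeo}(b) gives \eqref{LT}.
\end{proof}

\end{document}
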